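\documentclass[11pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry,amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{conjecture}[thm]{Conjecture}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\e}{\epsilon}
\newcommand{\fin}{\mathrm{fin}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Speh}{Speh}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title{Optimal Lifting for All Congruence Actions of $\SL_n(\Z)$}
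\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Suppose that $\SL_n(\Z)$ acts transitively on a set of $m$ points through a congruence quotient, which is automatic for $n\ge3$. We show that for all but $O(m^{2-\delta})$ pairs of points, the first is sent to the second by a matrix with entries at most $m^{1/(n^2-n)+\e}$. The exponent is best possible. This proves a conjecture of Kamber and Lavner. We also prove the Sarnak--Xue counting bound for norm balls and Sarnak's spherical density estimate, uniformly over all congruence subgroups of $\SL_n(\Z)$.
\end{abstract}
\maketitle

\section{Introduction}

The subject of optimal lifting begins with the following theorem of Sarnak (\cite{Sa}). We write $\|\gamma\|_\infty$ for the largest absolute value of an entry of $\gamma$.

\begin{thm}\label{thm:sarnak}
Fix $\e>0$. As $q\to\infty$, a proportion $1-o(1)$ of the elements of $\SL_2(\Z/q\Z)$ lift to some $\gamma\in\SL_2(\Z)$ with $\|\gamma\|_\infty\le q^{3/2+\e}$.
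\end{thm}

Let $n\geq2$ and $\Gamma=\SL_n(\Z)$. The ball $\|\gamma\|_\infty\le T$ contains $\asymp T^{n^2-n}$ elements of $\Gamma$ (\cite{DRS}). So in an action on $m$ points, no point can reach a positive proportion of the others until $T\gg m^{1/(n^2-n)}$. Kamber and Lavner (\cite{KL}) proved that this exponent is attained for almost all pairs when $\SL_3(\Z)$ acts on the projective plane, or on the complete flags, over a prime field. They also proposed the general statement.

\begin{conjecture}[\cite{KL}]\label{conj}
Fix $\e>0$, and let $\Lambda$ run through any sequence of congruence subgroups of $\Gamma$ with index $m\to\infty$. For a proportion $1-o(1)$ of the pairs $x,y\in\Gamma/\Lambda$, there is $\gamma\in\Gamma$ with $\gamma x=y$ and $\|\gamma\|_\infty\le m^{1/(n^2-n)+\e}$.
\end{conjecture}

The conjecture has since been proved for particular families. Principal congruence subgroups of squarefree level were treated by Assing and Blomer (\cite{AB}) together with Jana and Kamber (\cite{JK}), and those of arbitrary level by Assing, Blomer and Nelson (\cite{ABN}). Assing (\cite{As}) treated complete flags over a prime field. We prove the conjecture in full, with a power saving.

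\begin{thm}\label{thm:lift}
Let $\Lambda$ be a congruence subgroup of $\Gamma$ of index $m$, and let $T\ge1$. The proportion of pairs $x,y\in\Gamma/\Lambda$ for which there is no $\gamma\in\Gamma$ with $\gamma x=y$ and $\|\gamma\|_\infty\le T$ is
\[
\ll_{n,\e}(mT)^\e\left(\frac{m^{1/(n-1)}}{T^n}\right)^{1/2}.
\]
\end{thm}

For $n\ge3$, the congruence subgroup property shows that Theorem~\ref{thm:lift} covers every transitive action of $\Gamma$ on a finite set. For example, for an arbitrary modulus $q$, entries of size $q^{1/n+\e}$ suffice for the projective space $P^{n-1}(\Z/q\Z)$. The size is $q^{j(n-j)/(n^2-n)+\e}$ for the Grassmannian of $j$-planes, $q^{1/2+\e}$ for complete flags, and $q^{1+1/n+\e}$ for $\SL_n(\Z/q\Z)$. Exceptional pairs do occur, already for the projective plane (\cite{KL}).

The companion counting statement is the bound for norm balls predicted by Sarnak and Xue (\cite{SX}), averaged over the conjugates of $\Lambda$.

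\begin{thm}\label{thm:count}
With the same notation,
\[
\left|\{(\gamma,x)\in\Gamma\times\Gamma/\Lambda:\|\gamma\|_\infty\le T,\ \gamma x=x\}\right|
\ll_{n,\e}(mT)^\e\left(T^{n^2-n}+mT^{(n^2-n)/2}\right).
\]
\end{thm}

Both theorems come from the spectrum of $X_\Lambda=\Lambda\backslash\SL_n(\R)/\SO(n)$. A joint eigenfunction of the invariant differential operators has a parameter $\nu\in\C^n$ with $\sum\nu_i=0$. Put $\sigma(\nu)=\max_i|\Re\nu_i|$. This is $0$ for tempered eigenfunctions and $(n-1)/2$ for the constants.

\begin{thm}\label{thm:density}
There is $A=A(n)$ such that for $\sigma\ge0$ and $V\geq1$, the joint eigenfunctions in $L^2(X_\Lambda)$ with $\|\nu\|\le V$ and $\sigma(\nu)\ge\sigma$ span a space of dimension
\[
\ll_{n,\e}V^Am^{1-\frac{2\sigma}{n-1}+\e}.
\]
\end{thm}

This is Sarnak's density conjecture in the form studied in \cite{Bl,AB,ABN,As}. Those papers apply the Kuznetsov formula, with a separate analysis of ramified Kloosterman sums for each family. For cusp forms in their families, \cite{Bl} and \cite{ABN} obtain a better exponent than ours. For $n\ge4$ there is a stronger form of the conjecture, in terms of the integrability of matrix coefficients (see \cite{GK}), which we do not prove.

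Our argument compares two rates of growth. On the geometric side of the trace formula we count characteristic polynomials of height at most $Y$, and we show that they are organized in cosets of lattices. The cosets which meet the box at most once contribute no more than the identity does. For any other coset, the count grows at least linearly with $Y$. On the spectral side, a cusp form contributes $Y^{2\sigma}$, and $2\sigma\le1-2/(n^2+1)$ by Luo, Rudnick and Sarnak (\cite{LRS}). Hence the cusp forms never dominate. The rest of the spectrum is bounded by induction on $n$.

Implied constants may depend on $n$ and $\e$. They are ineffective, because we use the Brauer--Siegel theorem. The letter $C$ denotes a constant depending only on $n$. Both $C$ and $\e$ may change from line to line.

\subsection*{Structure of the article}
Section~\ref{sec:orbits} bounds the number of orbits of a congruence subgroup in terms of its index. Section~\ref{sec:spectral} states the adelic density estimate, Theorem~\ref{thm:adelic}, and prepares the analytic tools. Section~\ref{sec:proof} proves it, and Section~\ref{sec:final} deduces the three theorems above.

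\section{Counting Orbits}\label{sec:orbits}

In this section $H$ is an open subgroup of $\widehat\Gamma=\SL_n(\widehat\Z)$ of index $m$. Its level $q$ is the least integer such that $H$ contains the kernel of reduction modulo $q$. We put $\Z_q=\prod_{p\mid q}\Z_p$ and $\Q_q=\prod_{p\mid q}\Q_p$, and use freely that $\prod_{p^e\|q}(2e)^C\ll q^\e$. For $1\le b<n$ let
\[
S_b=\begin{pmatrix}\SL_b&*\\0&I_{n-b}\end{pmatrix},\qquad
U=\begin{pmatrix}I_{n-1}&*\\0&1\end{pmatrix}.
\]
The first lemma is a form of the familiar comparison between level and index (cf.~\cite[\S6.1]{LS}).

\begin{lem}\label{lem:level}
We have $q^{n-1-\e}\ll m$.
\end{lem}
\begin{proof}
Let $p^e\|q$. The kernel of reduction modulo $p^{e-1}$ in $\SL_n(\Z_p)$ is not contained in $H$. It is generated by the kernel modulo $p^e$ and the conjugates of $1+p^{e-1}E_{1n}$. After conjugating $H$, one prime at a time, we may assume that it contains none of these elementary matrices. Then $U/(U\cap H)$ has exponent $q$, so a character of $U$ of order $q$ occurs in $\C[\widehat\Gamma/H]$. Its conjugates under the normalizer of $U$ also occur, and there are $\gg q^{n-1-\e}$ of them.
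\end{proof}

The next proof uses Stein's analytic family of powers of the determinant (\cite{St}).

\begin{lem}\label{lem:frames}
For $1\le j<n$ we have $|S_{n-j}\backslash\widehat\Gamma/H|\ll m^{j/(n-1)+\e}$.
\end{lem}
\begin{proof}
For a Schwartz function $\Phi$ on $M_n(\Q_p)$ and $\Re s<1$, let
\[
\mathcal Z_s(\Phi)=\prod_{i=1}^n\frac{1-p^{s-i}}{1-p^{-i}}\int\Phi(x)|\det x|^{-s}dx.
\]
This distribution is left $\GL_n(\Z_p)$-invariant. Its value on the indicator of $M_n(\Z_p)g$ is $|\det g|^{n-s}$. By M\"obius inversion on the row lattice, these indicators span the left invariant Schwartz functions. Testing on them, we see that $\mathcal Z_s(\Phi)$ is a Laurent polynomial in $p^s$, that $\mathcal Z_s(\Phi)=\mathcal Z_{n-s}(\widehat\Phi)$, and that
\[
\mathcal Z_j(\Phi)=\int_{\GL_n(\Z_p)}\int_{\{\text{last $j$ rows of $x$ vanish}\}}\Phi(kx)\,dx\,dk.
\]

Take the product of these distributions over $p\mid q$. Let $\mathcal H\subset\GL_n(\Z_q)$ be the preimage of $H\bmod q$. Its additive volume $v$ is $\gg q^{-\e}/(mq)$. Put $\Phi(x)=\vol(\mathcal H\cap(\mathcal H+x))$. For $\Re s=0$ we have $\mathcal Z_s(\Phi)\ll q^\e\|\Phi\|_1=q^\e v^2$. For $\Re s=n$ we have $\mathcal Z_s(\Phi)\ll q^\e\|\widehat\Phi\|_1=q^\e v$. The three lines theorem gives $\mathcal Z_j(\Phi)\ll q^\e v^{2-j/n}$.

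Let $w_k$ consist of the last $j$ rows of $k^{-1}$. Projection to these rows sends the measure on $k^{-1}\mathcal H$ to the uniform measure of mass $v$ on $w_k\mathcal H$. Hence
\[
\mathcal Z_j(\Phi)=v^2\int\frac{dk}{\vol(w_k\mathcal H)}\ge v^2\,|S_{n-j}\backslash\widehat\Gamma/H|.
\]
So the number of double cosets is $\ll q^\e(mq)^{j/n}$, and Lemma~\ref{lem:level} finishes the proof.
\end{proof}

\begin{lem}\label{lem:transvections}
We have $|U\backslash\widehat\Gamma/H|\ll m^{n/(n+1)+\e}$.
\end{lem}
\begin{proof}
The conjugates of $U$ are the groups $U_v=\{1+\xi v:v\xi=0\}$, where $v$ is a primitive row vector and $\xi$ runs over integral column vectors. The number of double cosets is $m$ times the mean of $[U_v:U_v\cap H]^{-1}$. The group $U_v\cap H$ is the product of its $p$-parts, and the indices $m_p$ of $H_p=H\cap\SL_n(\Z_p)$ satisfy $\prod m_p\ge m$. So we may work at one prime $p^e\|q$, where the index takes at most $ne$ values. Let $\mathcal V\subset\Z_p^n$ be the set of primitive $v$ for which it equals $\iota$, and let $\alpha=\vol\mathcal V>0$. It suffices to show that
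\begin{equation}\label{eq:levelset}
(\alpha/\iota)^{n+1}\ll 1/m_p.
\end{equation}

Choose $v_1,\dots,v_n\in\mathcal V$ forming a basis of the lattice spanned by $\mathcal V$, and let $\delta\ge\alpha$ be the volume of that lattice. The set of $x\in\Z_p^n$ with $\prod|x_i|\le y$ has volume $\ll y^{1/2}$. Hence some $v_0=\sum x_iv_i\in\mathcal V$ has $\prod|x_i|\gg(\alpha/\delta)^2$.

Give the hyperplane $v_i\xi=0$ the measure $d\xi/d(v_i\xi)$, for which its integral points have volume $1$. The map $(\xi_0,\dots,\xi_n)\mapsto\sum\xi_iv_i$, from the product of these hyperplanes to $\mathfrak{sl}_n(\Q_p)$, has Jacobian $\delta^{n+1}\prod|x_i|\gg\alpha^{n+1}$. Indeed, passing to the basis $v_1,\dots,v_n$ gives a factor $\delta$ for each $\xi_i$. In that basis $\xi_1,\dots,\xi_n$ supply the off-diagonal entries, and $\xi_0$ supplies the diagonal with Jacobian $\prod|x_i|$.

Let $y_1,\dots,y_N$, $N=n^2-1$, be the union of bases of the $n+1$ lattices $(U_{v_i}\cap H_p)-1$. The polynomial map $t\mapsto\prod(1+t_ly_l)$ sends $\Z_p^N$ into $H_p$. Its Jacobian $J(t)$ with respect to the invariant volume form is a polynomial of bounded degree, with $|J(0)|\gg(\alpha/\iota)^{n+1}$. For such a polynomial $\int_{\Z_p^N}|J|\gg|J(0)|$, uniformly in $p$. By B\'ezout's theorem each fiber has $O(1)$ points with $J\ne0$. Thus $1/m_p\gg\int|J|$, which gives \eqref{eq:levelset}.
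\end{proof}

For $\omega\in S_b\backslash\widehat\Gamma/H$, let $H_\omega$ be the image of $S_b\cap\omega H\omega^{-1}$ in $\SL_b(\widehat\Z)$, and let $m_\omega$ be its index. Then $\sum m_\omega$ is the number of orbits of the unipotent radical of $S_b$ on $\widehat\Gamma/H$. We have therefore shown
\begin{equation}\label{eq:orbits}
\sum_\omega1\ll m^{\frac{n-b}{n-1}+\e},\qquad
\sum_\omega m_\omega\le m,\qquad
\sum_\omega m_\omega\ll m^{\frac n{n+1}+\e}\ \text{ if }b=n-1.
\end{equation}

\section{Spectral Preliminaries}\label{sec:spectral}

Let $G=\GL_n$ and $[G]=G(\Q)\R_{>0}\backslash G(\A)$. We identify $G(\R)/\R_{>0}$ with $G_\infty=\{|\det|=1\}$. Put $K_\infty=\mathrm O(n)$, $K_\fin=G(\widehat\Z)$ and $K=K_\infty K_\fin$, and let $K(q)\subset K_\fin$ be the kernel of reduction modulo $q$.

For a standard Levi subgroup $M$, let $\Pi(M)$ be the set of discrete automorphic representations of $M(\A)$ which are spherical at infinity and trivial on the connected center of $M(\R)$. For $\pi\in\Pi(M)$, let $\nu_\pi$ be its archimedean parameter and $\sigma(\pi)=\sigma(\nu_\pi)$. Let $\pi^q$ be the space of vectors fixed by $M(\A)\cap K_\infty K(q)$, a representation of $M(\Z/q\Z)$. We use the weight
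\[
W_Y(\pi)=Y^{2\sigma(\pi)}(1+\|\nu_\pi\|)^{-A}.
\]
From now on $q\ge3$ is arbitrary, and $H$ is a subgroup of $\SL_n(\Z/q\Z)$ of index $m$. The bounds \eqref{eq:orbits} apply to it through its preimage in $\widehat\Gamma$.

\begin{thm}\label{thm:adelic}
If $A$ is large enough in terms of $n$, then for every finite-dimensional representation $\varrho$ of $H$ and every $Y\ge1$,
\[
\sum_{\pi\in\Pi(G)}\dim\Hom_H(\varrho,\pi^q)\,W_Y(\pi)\ll(qY)^\e\,q\,(m+Y^{n-1})\dim\varrho.
\]
\end{thm}

The factor $q$ accounts for twists by Dirichlet characters.

\subsection*{Spherical functions}
Let $a_1\ge\dots\ge a_n$ be the singular values of $g\in G_\infty$, and put $\mathcal M(g)=\prod\max(1,a_i)$. Let $\phi_\nu$ be the spherical function, $\Xi=\phi_0$, and $\hat k(\nu)=\int k\phi_\nu$. We use the standard estimates (\cite{GV})
\begin{equation}\label{eq:spherical}
1\le\Xi(g)\prod a_i^{n-i}\ll\mathcal M(g)^\e,\qquad
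|\phi_\nu(g)|\le\Xi(g)\max_w\prod a_i^{\Re\nu_{w(i)}},
\end{equation}
where $w$ runs over permutations. We only consider unitary $\nu$, for which the numbers $\Re\nu_i$ are bounded and symmetric about $0$. For a large constant $c_0=c_0(n)$, define
\[
\kappa_Y=\Xi\cdot1_{\{a_1\le c_0Y,\ a_2\le c_0\}},\qquad
\beta_Y=\Xi\cdot1_{\{\mathcal M\le Y\}}.
\]
Then $\kappa_Y\le\beta_{CY}$, and $\hat\beta_Y(\nu)\ll Y^{2\sigma(\nu)+\e}$ by \eqref{eq:spherical}. The restriction on $a_2$ will remove most singular conjugacy classes.

For $0<y\le1$, let $g_y$ be the image of $\diag(y,1,\dots,1)$ in $G_\infty$, and let $\mu_y$ be the invariant probability measure on $K_\infty g_yK_\infty$. Put
\[
\eta_Y=\mu_1+\int_{1/Y}^1y^{1-n}\,\mu_y*\mu_y^*\,\frac{dy}y.
\]

\begin{lem}[Convolution Lemma]\label{lem:convolution}
For $Y\ge1$ and unitary $\nu$,
\[
(1+\|\nu\|)^{-C}Y^{2\sigma(\nu)}\ll\hat\eta_Y(\nu)\ll Y^{2\sigma(\nu)+\e}.
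\]
If $0\le h\le1$ is bi-$K_\infty$-invariant and supported in $\{a_1\le2\}$, then $\eta_Y*h*h^*\ll Y^\e\kappa_Y$.
\end{lem}
\begin{proof}
Write $\sigma=\sigma(\nu)$ and $V=1+\|\nu\|$. By \eqref{eq:spherical},
\begin{equation}\label{eq:sphere}
\phi_\nu(g_y)\ll y^{(n-1)/2-\sigma-\e},
\end{equation}
which gives the upper bound. Next, $\eta_Y*h*h^*\ll\eta_Y*\Xi=\hat\eta_Y(0)\Xi$. For $k\in K_\infty$, the matrix $g_ykg_y^{-1}$ has norm at most $1/y$, and norm at most $1$ on the hyperplane $e_1^\perp$. So it has $a_2\le1$, and the last assertion follows.

For the lower bound, let $d_i$ be the leading principal minors of $I-xx^t$, where $x\in\R^n$ and $|x|^2=1-y^2$. Harish-Chandra's formula says that $\phi_\nu(g_y)$ is the mean over such $x$ of $\prod(d_i/d_{i-1})^{(\nu_i+i-(n+1)/2)/2}$. Substitute $x_i=z_i\sqrt{d_{i-1}}$ with $z_i\in(-1,1)$. Then $d_i/d_{i-1}=1-z_i^2$, $y^2=d_n$ and $dx=\prod(1-z_i^2)^{(n-i)/2}dz$. Integrating against $y^{s-(n+3)/2}dx$ over the unit ball gives, for $\Re s>\sigma$,
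\[
\int_0^1\psi(y)y^s\frac{dy}y=c_n\prod_{i=1}^n\frac{\Gamma((s+\nu_i)/2)}{\Gamma((s+\nu_i+1)/2)},
\qquad\psi(y)=\frac{\phi_\nu(g_y)(1-y^2)^{(n-2)/2}}{y^{(n-1)/2}},
\]
with $c_n>0$. Order the parameters so that $\Re\nu_1=-\sigma$. Fix $u_0\in C_c^\infty(1,2)$ with $\int u_0\,dy/y=1$, and put $u=\prod_{j\ge2}(y\partial_y+\nu_j)(u_0y^{-\nu_1})\ll V^n$. Express $\int\psi(y)u(Yy)\,dy/y$ by Mellin inversion, and move the contour to $\Re s=\sigma-1/2$. The factors $s+\nu_j$ cancel all poles except a simple one at $s=-\nu_1$. Since $|\Gamma(z+1)/\Gamma(z+1/2)|\gg1$ for $\Re z\ge0$, we obtain
\[
\int\psi(y)u(Yy)\frac{dy}y=c(\nu)Y^{-\nu_1}+O(V^nY^{\sigma-1/2}),\qquad|c(\nu)|\gg1.
\]
For $Y\ge CV^{2n}$ the lower bound follows by Cauchy--Schwarz. For smaller $Y$ it follows from $\hat\eta_Y\ge1$.
\end{proof}

\subsection*{Truncated traces}
To $x\in[G]$ we attach the lattice $x_\infty^{-1}(\Q^n\cap x_\fin\widehat\Z^n)$, rescaled to covolume $1$. For $R\ge2$, let $\Omega_R$ be the set of $x$ whose lattice has no nonzero vector shorter than $1/R$. Such a lattice has a basis of vectors of length $\ll R^{n-1}$. Define
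\[
I(\Phi,R)=\int_{\Omega_R}\sum_{\gamma\in G(\Q)}\Phi(x^{-1}\gamma x)\,dx.
\]
For a standard parabolic subgroup $P=MU_P$, define $I_M$ in the same way, truncating each block. Let $\Phi^P(x)=\int_K\int_{U_P(\A)}\Phi(k^{-1}xuk)\,du\,dk$ be the constant term, as a function on $M(\A)^1$.

Let $\widetilde H\subset K_\fin$ be the preimage of $H$, and let $F=[K_\fin:\widetilde H]1_{\widetilde H}$. Thus $F(1)\le qm$. Put
\[
\mathcal S_M(Y)=\sum_{L\subset M}\ \sum_{\pi\in\Pi(L)}\dim(\Ind\pi^q)^H\,W_Y(\pi),
\]
where $L$ runs over standard Levi subgroups and $\Ind$ is parabolic induction to $G(\Z/q\Z)$. We write $\int d\varpi$ for the full spectral decomposition of $L^2([G]/K_\infty\widetilde H)$.

The next proposition is a consequence of the work of Arthur and of Finis, Lapid and M\"uller. The idea of using it to control Eisenstein series in lifting problems is due to Jana and Kamber (\cite{JK}).

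\begin{prop}\label{prop:trace}
Fix $A$ and a bi-$K_\infty$-invariant $h\in C_c^\infty(G_\infty)$. Then
\begin{align}
\int Y^{2\sigma(\nu_\varpi)}|\hat h(\nu_\varpi)|^2\|\varpi\|_{L^2(\Omega_R)}^2\,d\varpi&\ll_{A,h}(qRY)^\e\mathcal S_G(Y),\label{eq:localmass}\\
I_M\left((\beta_Y\otimes F)^P,R\right)&\ll_A(qRY)^\e\mathcal S_M(Y).\label{eq:balltrace}
\end{align}
\end{prop}
\begin{proof}
We use three facts about Arthur's distribution $J^T$, for $G$ and for its Levi subgroups.

(a) Suppose that $\Phi$ is supported in $\{\log\|x\|\le N\}$ and that all simple roots are at least $C(1+N)$ at $T$. Then $J^T(\Phi)$ is the integral over the diagonal of the automorphic kernel of $\Phi$, with the truncation operator applied in both variables (\cite[\S2]{Ar2}).

(b) We have $J^T(\Phi)=\sum_Pp_P(T)J^M(\Phi^P)$, where the $p_P$ are fixed polynomials and $J^M$ is the value at $T=0$ of the distribution for $M$ (\cite[\S2]{Ar1}).

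(c) The distribution $J^M(\Phi)$ is a fixed finite linear combination of integrals of
\[
\tr\left(\Delta(\lambda)\,\mathsf M\,\Ind_L^M(\pi_\lambda)(\Phi)\right),
\]
summed over the discrete spectrum of a Levi subgroup $L\subset M$. Here $\lambda$ runs over a subspace of $i\mathfrak a_L^*$, $\mathsf M$ is unitary, and $\Delta(\lambda)$ is built from intertwining operators and their first derivatives (\cite{FLM1}). On the $K_\infty K(q)$-fixed vectors induced from $\pi$,
\[
\int\|\Delta(\lambda)\|(1+\|\lambda\|)^{-C}d\lambda\ll q^\e(1+\|\nu_\pi\|)^C.
\]
This follows from properties (TWN) and (BD), which hold for $\GL_n$ (\cite[\S\S5, 7]{FLM2}).

Let $h_1=(1+\mathcal L)^Ch$, where $\mathcal L$ is the positive Laplacian, and let $k=\eta_Y*h_1*h_1^*$. By Lemma~\ref{lem:convolution}, for every $N$,
\[
Y^{2\sigma(\nu)}|\hat h(\nu)|^2\ll\hat k(\nu)\ll_NY^{2\sigma(\nu)+\e}(1+\|\nu\|)^{-N}.
\]
The function $\Phi=k\otimes F$ and its constant terms are positive definite. The spherical transform of $k^P$ is an integral of $\hat k(\nu+\lambda)$ over imaginary $\lambda$ in the central directions of $M$. The trace of $F^P$ on a representation is the trace of $F$ on the induced representation.

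Take $T$ of size $\asymp\log(RY)$, large enough for (a) and large enough that truncation does not change functions on $\Omega_R$. By positivity, $I_M(\Phi^P,R)\le J^{M,T}(\Phi^P)$. By (b) and (c), the right side is $\ll(qRY)^\e\mathcal S_M(Y)$. The case $M=G$ gives \eqref{eq:localmass}. For \eqref{eq:balltrace}, take $h$ to be a nonnegative bump function. Then $\beta_Y\ll\beta_{CY}*h*h^*$, and the transform of this majorant is $\ll Y^\e\hat k$ in absolute value. Now compare the spectral expansions on $M$.
\end{proof}

In the opposite direction we only need cusp forms.

\begin{lem}\label{lem:cusp}
For $V,Y\ge1$,
\[
\sum_{\substack{\pi\in\Pi(G)\ \mathrm{cuspidal}\\ \|\nu_\pi\|\le V}}\dim\Hom_H(\varrho,\pi^q)Y^{2\sigma(\pi)}
\ll V^CY^\e\,I\left(\kappa_Y\otimes F,(qV)^C\right)\dim\varrho.
\]
\end{lem}
\begin{proof}
Let $\varphi\in\pi^q$ be a unit cusp form. At a point of a Siegel set outside $\Omega_R$, some simple root is $\gg R^{1/C}$. The corresponding torus $U_P(q\Z)\backslash U_P(\R)$ has diameter $\ll qR^{-1/C}$, and $\varphi$ has mean zero on it. Poincar\'e's inequality bounds the mass of $\varphi$ outside $\Omega_R$ by $O(q^2R^{-2/C}\|\nabla\varphi\|_2^2)$, and $\|\nabla\varphi\|_2\ll V$. So half of the mass lies in $\Omega_{(qV)^C}$.

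Choose a smooth $h$ as in Lemma~\ref{lem:convolution}, supported within a small multiple of $1/V$ of $K_\infty$, with $|\hat h(\nu)|\gg V^{-C}$ for $\|\nu\|\le V$. The function $(\eta_Y*h*h^*)\otimes F\,\overline{\tr\varrho}$ is positive definite, and is $\ll Y^\e(\kappa_Y\otimes F)\dim\varrho$ in absolute value. Expand its truncated trace spectrally, keep only the cusp forms in question, and apply Lemma~\ref{lem:convolution}.
\end{proof}

\section{Proof of Theorem~\ref{thm:adelic}}\label{sec:proof}

For $n=1$ the theorem just counts Dirichlet characters. Let $n\ge2$, assume the theorem in all smaller dimensions, and take $A$ at least $n$ times each of the earlier exponents.

\subsection*{The non-cuspidal spectrum}

\begin{lem}\label{lem:eisenstein}
For $M\ne G$ we have $\mathcal S_M(Y)\ll(qY)^\e q(m+Y^{n-1})$.
\end{lem}
\begin{proof}
Let $a<n$ and let $\tau$ be an irreducible representation of $\GL_a(\Z/q\Z)$. We claim that
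\begin{equation}\label{eq:regularrep}
\sum_{\pi\in\Pi(\GL_a)}\dim\Hom(\tau,\pi^q)W_1(\pi)\ll q^\e\dim\tau.
\end{equation}
The left side is unchanged when $\tau$ is twisted by any of the $\gg q^{1-\e}$ even characters modulo $q$. Its sum over all twists is $\ll q^{1+\e}\dim\tau$, by the induction hypothesis for the restriction of $\tau$ to $\SL_a(\Z/q\Z)$. This proves the claim.

Now let $\pi=\pi_1\otimes\dots\otimes\pi_r\in\Pi(L)$. Reordering the blocks does not change the induced representation, so we may assume $\sigma(\pi)=\sigma(\pi_1)$. Let $b<n$ be the size of the first block. By \eqref{eq:regularrep}, at a cost of $q^\e$ we may replace the weighted sum over $\pi_2,\dots,\pi_r$ by the regular representations of the other blocks. The induced representation then embeds, over $\SL_n(\Z/q\Z)$, into $\Ind_{S_b}^{\SL_n}\pi_1^q$. By Mackey's formula, the induction hypothesis and \eqref{eq:orbits}, the contribution is
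\[
\ll q^\e\sum_\omega\sum_{\pi_1}\dim(\pi_1^q)^{H_\omega}W_Y(\pi_1)
\ll(qY)^\e q\left(m+m^{\frac{n-b}{n-1}}Y^{b-1}\right).
\]
The last term is a weighted geometric mean of $m$ and $Y^{n-1}$.
\end{proof}

For the residual spectrum we need a local fact. Whittaker models are taken with respect to an unramified additive character.

\begin{lem}\label{lem:whittaker}
Let $\tau$ be an irreducible generic unitary representation of $\GL_d(\Q_p)$, with $2\le d\le n$. Let $W\ne0$ be a Whittaker function of $\tau$ fixed by the principal congruence subgroup of level $p^e$, $e\ge1$. Then $W(ak)\ne0$ for some $k\in\GL_{d-1}(\Z_p)$ and some $a=\diag(p^{l_1},\dots,p^{l_{d-1}},1)$ with $|l_i|\le Ce$.
\end{lem}
\begin{proof}
If $a=\diag(p^{l_i})$, $k\in\GL_d(\Z_p)$ and $W(ak)\ne0$, then invariance forces $l_i-l_{i+1}\ge-e$. The same holds for the dual Whittaker function. Let $\chi$ be the indicator of $(0,\dots,0,1)+p^e\Z_p^d$, and consider the Rankin--Selberg integral $\Psi(s,W,\overline W,\chi)$ as a Laurent series in $z=p^{-s}$. The coefficient of $z^j$ is nonzero exactly when $W$ is nonzero at an element of the mirabolic subgroup whose determinant has valuation $j$. Restriction to that subgroup is injective, so $\Psi\ne0$.

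By the local functional equation (\cite{JPSS}), $z^c\Psi/L(s,\tau\times\tilde\tau)$ is a constant multiple of the dual normalized integral at $1-s$. Here $c\ge0$ is the conductor exponent. Since $\hat\chi$ is supported in $p^{-e}\Z_p^d$, the dual normalized integral is a Laurent polynomial in $z^{-1}$ with exponents at least $-Ce$. The $L$-factor is a power series in $z$ with constant term $1$. So the lowest exponent of $z$ in $\Psi$ is at most $Ce$. This gives a point with $l_d=0$, $\sum l_i\le Ce$ and $l_i-l_{i+1}\ge-e$, as required.
\end{proof}

\begin{lem}\label{lem:residual}
The non-cuspidal $\pi\in\Pi(G)$ satisfy the bound of Theorem~\ref{thm:adelic}.
\end{lem}
\begin{proof}
There are at most $q$ characters, and they contribute at most $qY^{n-1}\dim\varrho$. By M\oe glin and Waldspurger (\cite{MW}), every other residual representation is $\pi=\Speh(\tau,\ell)$, with $\tau$ cuspidal on $\GL_d$, $n=d\ell$ and $d,\ell\ge2$. It is not generic. Its constant term along the parabolic of type $(n-j,j)$ vanishes unless $j=di$, and then takes values in a twist of $\Speh(\tau,\ell-i)\otimes\Speh(\tau,i)$ by powers of $|\det|$ (see \cite{JL}, and also \cite{OS}).

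Put $b=n-d$ and $\pi'=\Speh(\tau,\ell-1)\in\Pi(\GL_b)$. For fixed $d$, the representation $\pi'$ determines $\pi$, and
\begin{equation}\label{eq:spehrange}
2\sigma(\pi)-1=2\sigma(\pi')=\ell-2+2\sigma(\tau)\le\frac{n-3}2.
\end{equation}
Here we used Selberg's bound $\sigma(\tau)\le1/4$ for $d=2$, and $\sigma(\tau)\le1/2$ for $d\ge3$.

Let $Q$ be the parabolic of type $(b,d)$. The constant term $\varphi_Q$ of $\varphi\in\pi^q$ defines a function $S_{n-1}(\Z_q)\to(\pi')^q\otimes\tau^q$. We claim that this function determines $\varphi$. If it vanishes, then by the Iwasawa decomposition $\varphi_Q$ vanishes on $P_n(\Q_q)G(\A^q)$. Here $P_n$ is the mirabolic subgroup and $\A^q$ denotes the adeles away from $q$. The Fourier expansion of Piatetski-Shapiro and Shalika writes $\varphi$ as a sum of left $P_n(\Q)$-translates of functions $\varphi^{(j)}$, $1\le j\le n$. The function $\varphi^{(j)}$ is the Whittaker coefficient, in the second block, of the constant term of type $(n-j,j)$. By the facts recalled above, only $j=d$ occurs. So $\varphi$ vanishes on $G(\Q)G(\A^q)$, which is dense. This proves the claim.

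Lemma~\ref{lem:whittaker} provides a set of $O(q^\e)$ diagonal matrices $a\in\GL_d(\Q_q)$, independent of $\tau$. Evaluate the Whittaker functions in $\tau^q$ at these matrices. We get an equivariant map
\[
\pi^q\longrightarrow\bigoplus_a\Ind_{S'(\Z/q\Z)}^{S_{n-1}(\Z/q\Z)}\left((\pi')^q\otimes\psi_a\right).
\]
Here $S'$ is the product of $\SL_b$ and the unipotent radical of type $(b,1,\dots,1)$, and $\psi_a$ is the Whittaker character of the last $d\times d$ block, conjugated by $a$. We omit those $a$ for which $\psi_a$ is not defined modulo $q$, as evaluation there is zero. The map is injective by the claim and Lemma~\ref{lem:whittaker}. Indeed, each $k\in\GL_{d-1}(\Z_q)$ extends to an element of $S_{n-1}(\Z_q)$ by correcting the determinant in the first block, and that block acts invertibly on $(\pi')^q$.

Let $0\le s\le(n-3)/2$, and let $N(s)$ be the sum of $\dim\Hom_H(\varrho,\pi^q)W_1(\pi)$ over our $\pi$ with $2\sigma(\pi')\ge s$. Apply Mackey's formula to $H\cap S_{n-1}$. Each double coset $\omega\in S'\backslash S_{n-1}/(H\cap S_{n-1})$ gives a subgroup $H_\omega\subset\SL_b(\Z/q\Z)$ of some index $m_\omega$. For each $a$ it contributes $\dim\Hom_{H_\omega}(\varrho',(\pi')^q)$, where $\varrho'$ is independent of $\pi$ and $\dim\varrho'\le\dim\varrho$. The induction hypothesis with $Y=m_\omega^{1/(b-1)}$ gives
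\[
N(s)\ll q^{1+\e}\dim\varrho\sum_\omega m_\omega^{1-s/(b-1)}.
\]

The groups $H_\omega$ arise from the image $H'$ of $H\cap S_{n-1}$ in $\SL_{n-1}$ by repeating the construction of \eqref{eq:orbits}, lowering the dimension by one each time. Suppose that one step replaces a subgroup of $\SL_r$ of index $\mu$ by subgroups of $\SL_{r-1}$ of indices $\mu_i$. By \eqref{eq:orbits} and H\"older's inequality, for $0\le\theta\le1$,
\[
\sum_i\mu_i^{1-\theta}\ll q^\e\mu^{\frac{(1-\theta)r}{r+1}+\frac\theta{r-1}}
\le q^\e\mu^{1-\theta\frac{r-2}{r-1}}.
\]
For $b<r\le n-2$ use the weaker bound, which changes the exponent $1-s/(r-2)$ into $1-s/(r-1)$. For $r=n-1$ use the stronger one, with $\theta=s/(n-3)\le1/2$. Finally, $H'$ has index $\ll m^{n/(n+1)+\e}$ by \eqref{eq:orbits}. So $\sum_\omega m_\omega^{1-s/(b-1)}\ll q^\e m^E$, where
\[
E=\frac n{n+1}\left(\frac{(1-\theta)(n-1)}n+\frac\theta{n-2}\right)\le1-\frac{s+1}{n-1}.
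\]
Both sides are affine in $\theta$. The inequality reduces to $n\ge3$ at $\theta=0$, and to $n\ge4$ at $\theta=1/2$. It follows that $N(s)Y^{s+1}\ll q^{1+\e}(m+Y^{n-1})\dim\varrho$. Partial summation over the range \eqref{eq:spehrange} completes the proof.
\end{proof}

\subsection*{The growth inequality}
Fix an integer $q_0$, large in terms of $n$ and $c_0$. Replace $q$ by $qq_0$, and $H$ by the part of its preimage which is trivial modulo $q_0$. This changes $q$ and $m$ by bounded factors and does not decrease the sum in Theorem~\ref{thm:adelic}. So we may assume that $q_0\mid q$ and that $H$ is trivial modulo $q_0$.

\begin{prop}\label{prop:growth}
For $Y\ge1$, $R\ge2$ and every integer $Z\ge1$,
\[
I(\kappa_Y\otimes F,R)\ll(qRYZ)^\e\left(q(m+Y^{n-1})+Z^{-1}\mathcal S_G(YZ)\right).
\]
\end{prop}

Write $\Phi=\kappa_Y\otimes F$, and suppose that $\Phi(x^{-1}\gamma x)\ne0$. The characteristic polynomial $f$ of $\gamma$ has integer coefficients of size $O(Y)$ and constant term $(-1)^n$. It is congruent to $(t-1)^n$ modulo $q_0$. We claim that one of the following holds:
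\begin{enumerate}
\item $f$ is a product of two coprime nonconstant polynomials over $\Q$;
\item $\gamma$ is unipotent;
\item $\gamma$ has a cyclic vector.
\end{enumerate}
If (1) and (3) fail, then all eigenvalues are Galois conjugate, and every eigenspace has dimension at least $2$. So all eigenvalues are bounded by $a_2(x_\infty^{-1}\gamma x_\infty)\le c_0$. The congruence then forces $f=(t-1)^n$. As $\Phi\ge0$, we may bound the three cases separately.

\subsection*{Case 1: coprime factors}
Here $\gamma$ is conjugate to $\gamma_Mu\in M(\Q)U_P(\Q)$, where $P$ is maximal and the blocks of $\gamma_M$ have coprime characteristic polynomials $f_1,f_2$. Unfold the integral to $P(\Q)\R_{>0}\backslash G(\A)$.

The subspace stabilized by $P$ is the image of $f_2(\gamma)$, and $x_\infty^{-1}f_2(\gamma)x_\infty$ is an endomorphism of the lattice of $x$ with norm $\ll Y^C$. So for $x\in\Omega_R$, the successive minima of the corresponding sublattice and quotient lattice lie between $(RY)^{-C}$ and $(RY)^C$. In Iwasawa coordinates, both blocks of $x$ therefore lie in $\Omega_{(RY)^C}$, and the split central variable lies in a set of measure $\ll\log(RY)$. We keep only these restrictions.

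Since $f_1$ and $f_2$ are coprime, $v\mapsto\gamma_M^{-1}v^{-1}\gamma_Mv$ is a rational linear automorphism of $U_P$. The sum over $u\in U_P(\Q)$ and the integral over $U_P(\Q)\backslash U_P(\A)$ thus combine to an integral over $U_P(\A)$. The contribution is
\[
\ll\log(RY)\sum_PI_M\left(\Phi^P,(RY)^C\right)\ll(qRY)^\e q(m+Y^{n-1}),
\]
by \eqref{eq:balltrace} and Lemma~\ref{lem:eisenstein}.

\subsection*{Case 2: unipotent elements}
There are finitely many classes. Fix a representative $\gamma$, with centralizer $G_\gamma$, and use $F\le qm1_{K_\fin}$. Let $v(R)$ be the measure of the set of
\[
x\in G_\gamma(\Q)\R_{>0}\backslash\left(G_\gamma(\R)\times G(\A_\fin)\right)
\]
which map into $\Omega_R$ and satisfy $x_\fin^{-1}\gamma x_\fin\in K_\fin$.

Unfold the contribution of the class. On the support of the integrand, $x_\infty^{-1}\gamma x_\infty$ is represented in a reduced basis of the lattice by an integer matrix with entries at most $(RY)^C$. The matrices conjugating it to $\gamma$ are the invertible solutions of a linear system, so there is an integral one of size at most $(RY)^C$. Hence the coset $G_\gamma(\R)x_\infty$ has a representative in $G_\infty$ of norm at most $(RY)^C$. By Fubini's theorem the contribution is
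\[
\ll qm\,v\left((RY)^C\right)\int_{G_\gamma(\R)\backslash G(\R)}\kappa_Y(g^{-1}\gamma g)\,dg.
\]
Every unipotent class of $\GL_n$ is Richardson, and the last integral is a constant multiple of $\int_{U_P(\R)}\kappa_Y$ for some $P$ (\cite{Ho}). It is $\ll Y^\e$, since $\Xi\cdot(\log2a_1)^{-C}$ is integrable on $U_P(\R)$ (\cite{HC}).

The same unfolding, for a fixed nonnegative bump function $h$ which is positive near $\gamma$, gives $v(R)\ll I(h\otimes1_{K_\fin},CR)$. On a Siegel set, counting matrix entries bounds the diagonal kernel of $h\otimes1_{K_\fin}$ by a multiple of the modulus character of the Borel subgroup. Hence $v(R)\ll(\log R)^{n-1}$. So Case 2 contributes $\ll(RY)^\e qm$.

\subsection*{Case 3: cyclic elements}
Identify $f=t^n+f_1t^{n-1}+\dots+f_{n-1}t+(-1)^n$ with $(f_1,\dots,f_{n-1})\in\Z^{n-1}$, and let $\|f\|$ be the maximum norm. Let $C_f$ be the companion matrix with first row $(-f_1,\dots,-f_{n-1},(-1)^{n-1})$ and ones on the subdiagonal. For $w\in\Z^{n-1}$,
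\begin{equation}\label{eq:companion}
C_{f+w}=u(w)C_f,\qquad u(w)=1-e_1(0,w_1,\dots,w_{n-1}),
\end{equation}
and $u$ is a homomorphism.

Put $E=\Q[C_f]$ and $\mathcal O=\Z[C_f]$. The centralizer of $C_f$ is $E^\times$, and $z\mapsto ze_1$ identifies $\mathcal O$ with $\Z^n$. At a place $v$, use this identification to define $dz$, and give $E_v^\times$ the measure $dz/|\det z|$. Substituting $gze_1$ as a new variable gives
\begin{equation}\label{eq:cyclic}
\int_{G(\Q_v)}\Psi(g)\chi(ge_1)|\det g|\,dg=\int_{G(\Q_v)/E_v^\times}\Psi\cdot\int_{\Q_v^n}\chi
\end{equation}
for $\chi\ge0$ and right $E_v^\times$-invariant $\Psi\ge0$.

On row vectors, $C_f$ acts as multiplication by $t$ on $\Z[t]/(f)$, in the basis $t^{n-1},\dots,1$. So for integral $g\in G(\A_\fin)$, the matrix $gC_fg^{-1}$ is integral exactly when the row lattice of $g$ is an ideal of this ring. We need to count such ideals. The first assertion below also follows from \cite{Se}.

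\begin{lem}\label{lem:ideals}
The ring $\Z[t]$ has $\ll c^{1+\e}$ ideals of index $c$. Of these, $\ll c^{1+\e}/\rad(c)$ contain a given monic polynomial $f$ of degree $n$.
\end{lem}
\begin{proof}
For an ideal $J$ of index $c$, let $d_i\Z$ be the set of coefficients of $t^i$ in its elements of degree at most $i$. Then $d_i\mid d_{i-1}$ and $\prod d_i=c$, which leaves $\ll c^\e$ sequences. Choose $P_i\in J$ with leading term $d_it^i$. Then $(d_{i-1}/d_i)P_i-tP_{i-1}$ lies in the span of $P_0,\dots,P_{i-1}$. Modulo that span there are at most $(d_{i-1}/d_i)^i$ choices for $P_i$, and the product of these numbers is $c$.

The translations $t\mapsto t+a$ permute the ideals of index $c$. For each $p\mid c$, the ideal $J$ has a zero in $\overline{\mathbb F}_p$. So the $a$ for which the translate of $J$ contains $f$ lie in at most $n$ classes modulo $p$. Averaging over $a$ gives the second assertion.
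\end{proof}

Let $D=(RY)^C$ with $C$ large, and define
\[
\mathcal G=\{g\in M_n(\Z_q):|\det g|\ge1/D\},\qquad
\lambda(f)=\int_{\mathcal G}1_{\widetilde H}(gC_fg^{-1})|\det g|\,dg,
\]
where $\GL_n(\Z_q)$ has measure $1$. We compare sums of $\lambda(f)$ with truncated traces in both directions. The first comparison unfolds with a cyclic vector, as in the work of Jacquet and Zagier (\cite{JZ}).

\begin{lem}\label{lem:upper}
Case 3 contributes $\ll(RY)^\e F(1)\sum_{\|f\|\le CY}\lambda(f)$.
\end{lem}
\begin{proof}
Let $B=CR^{n-1}$. For $x\in\Omega_R$, the lattice of $x$ has $\gg B^n$ vectors of length at most $B$ which are cyclic for $x_\infty^{-1}\gamma x_\infty$, because the other vectors lie on a hypersurface of degree $n$. Such a vector and its images generate a sublattice of index $c\ll B^nY^{n^2}$, so $c\le D$.

Insert the sum over these vectors. The group $G(\Q)$ acts simply transitively on the pairs consisting of a matrix with polynomial $f$ and a cyclic vector. Unfold at $(C_f,e_1)$ and put $g=x^{-1}$. Then $g_\fin$ is integral and $c=|\det g_\fin|^{-1}$, so the contribution is
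\[
\ll B^{-n}\sum_{\|f\|\le CY}\int_{\substack{g_\fin\text{ integral},\ c\le D\\ c^{1/n}|g_\infty e_1|\le B}}\Phi(gC_fg^{-1})\,dg.
\]
The integral over $g_\infty\in G_\infty$ is at most $B^n/c$ times
\[
\theta(f)=\int_{G_\infty}\kappa_Y(gC_fg^{-1})|ge_1|^{-n}dg.
\]
If $f$ is a squarefree real polynomial, \eqref{eq:cyclic} shows that $\theta(f)$ is comparable to $|\operatorname{disc}f|^{1/2}$ times the usual orbital integral. Harish-Chandra (\cite{HC}) proved that these normalized orbital integrals of $\Xi\cdot(\log2a_1)^{-C}$ are uniformly bounded. Fatou's lemma extends the bound to all $f$. Hence $\theta(f)\ll Y^\e$.

What remains is the integral of $F(gC_fg^{-1})|\det g|$ over the finite adeles. By Lemma~\ref{lem:ideals}, the primes not dividing $q$ give a factor $\ll\sum_{c\le D}c^\e/\rad(c)\ll D^\e$. The primes dividing $q$ give at most $F(1)\lambda(f)$.
\end{proof}

\begin{lem}\label{lem:lower}
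For every $X\ge2$,
\[
F(1)\sum_{\|f\|\le X}\lambda(f)\ll(qX)^\e\,I\left(\beta_{CX}\otimes F,(DX)^C\right).
\]
\end{lem}
\begin{proof}
Let $\Omega=\Omega_{(DX)^C}$. The conjugacy class of $C_f$ contributes
\begin{equation}\label{eq:class}
\int_{G(\A)/E_\A^\times}(\beta_{CX}\otimes F)(gC_fg^{-1})
\vol\{z\in E_\A^\times/E^\times\R_{>0}:(gz)^{-1}\in\Omega\}\,dg
\end{equation}
to the truncated trace. Here we renormalize the measures at the finite places so that $\vol\mathcal O_p^\times=1$. This changes each local measure by a factor of at most $2^n$. We restrict the outer integral to a product of local sets.

At $p\nmid q$ take the image of $G(\Z_p)$, which gives the factor $1$. At $q$ take the image of $\mathcal G$. By \eqref{eq:cyclic} with $\chi=1_{\Z_q^n}$, it gives a factor $\gg q^{-\e}F(1)\lambda(f)$.

At infinity, let $r_1\ge\dots\ge r_n$ be the absolute values of the roots of $f$, and put $a=\diag(1,r_1,r_1r_2,\dots,r_1\cdots r_{n-1})$. Since $f_j\ll r_1\cdots r_j$, the matrix $aC_fa^{-1}$ is a bounded element of $G_\infty$ times $\diag(r_i)$. Also $\prod\max(1,r_i)\ll X$. Fix a compact neighborhood $\mathcal U$ of $1$ in $G(\R)$. For $g\in\mathcal Ua$, \eqref{eq:spherical} gives
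\[
\beta_{CX}(gC_fg^{-1})\gg\prod r_i^{i-n}=(\det a)^{-1},
\]
and $|ge_1|\ll1$. By \eqref{eq:cyclic}, the image of $\mathcal Ua$ gives a factor $\gg1$.

It remains to show that the volume in \eqref{eq:class} is $\gg X^{-\e}$ for these $g$. Let $E_i$ be the residue fields of $E$. Consider those $z$ whose image in the ideles of each $E_i$ has norm between $1$ and $2$. The nilradical of $E$ contributes a unipotent group of Tamagawa volume $1$. So, with the convergence factors $\prod_i\zeta_{E_i,p}(1)$, the class number formula gives these $z$ a volume $\asymp\prod_i\operatorname{Res}_{s=1}\zeta_{E_i}$. This is $\gg X^{-\e}$ by the Brauer--Siegel theorem, as the discriminants are at most $X^C$. Our normalization differs from this one by a bounded factor at each prime dividing the discriminant of the squarefree part of $f$, and agrees with it elsewhere. So the volume is still $\gg X^{-\e}$.

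For such $z$, the lattice $L_z=z_\infty(E\cap z_\fin^{-1}\widehat{\mathcal O})$ has covolume $\asymp1$ and is stable under $C_f$. Let $v=z_\infty y$ be a nonzero vector in it, and let $r=\dim Ey$. The adelic determinant of $z$ on the ideal $Ey$ has norm $\asymp1$, and $\mathcal O\cap Ey$ has covolume at least $1$. Hence the part of $L_z$ in the real span of $Ey$ has covolume $\gg1$. It contains the independent vectors $v,C_fv,\dots,C_f^{r-1}v$, so $|v|\gg X^{-C}$. Passing from $z$ to $gz$ enlarges the lattice by an index at most $D$, and distorts it by a factor at most $X^C$. Thus $(gz)^{-1}\in\Omega$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:growth}]
Only Case 3 remains. Let $X=CY$ be the bound in Lemma~\ref{lem:upper}. For $g\in\mathcal G$, let $N_g(X)$ be the number of $f$ with $\|f\|\le X$ and $gC_fg^{-1}\in\widetilde H$. By \eqref{eq:companion}, the set of all $f$ satisfying the last condition is empty or a coset of a subgroup of $\Z^{n-1}$. We claim that
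\begin{equation}\label{eq:progression}
N_g(X)\le1+Z^{-1}N_g(5XZ).
\end{equation}
If $N_g(X)\ge2$, the subgroup has a nonzero element of norm at most $2X$. Some multiple $w$ of it has $2X<\|w\|\le4X$. The translates of our $N_g(X)$ points by $0,w,\dots,(Z-1)w$ are all distinct and have norm at most $5XZ$. This proves \eqref{eq:progression}.

If $N_g(X)>0$, the row lattice of $g$ comes from an ideal of $\Z[t]$ of index $c=|\det g|^{-1}$. By Lemma~\ref{lem:ideals}, these $g$ have total mass
\[
\int_{\{g\in\mathcal G:N_g(X)>0\}}|\det g|\,dg\ll\sum_{c\le D,\ c\mid q^\infty}c^\e\ll(qD)^\e.
\]
Integrating \eqref{eq:progression} over them gives
\[
\sum_{\|f\|\le X}\lambda(f)\ll(qD)^\e+Z^{-1}\sum_{\|f\|\le5XZ}\lambda(f).
\]
Now combine Lemma~\ref{lem:upper}, Lemma~\ref{lem:lower} and \eqref{eq:balltrace} for $M=G$. Since $F(1)\le qm$ and $\mathcal S_G(CYZ)\ll\mathcal S_G(YZ)$, the proposition follows.
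\end{proof}

\subsection*{The cuspidal spectrum}
Let $\mathcal C_\varrho(Y)$ be the cuspidal part of the sum in Theorem~\ref{thm:adelic}, and write $\mathcal C(Y)$ when $\varrho$ is trivial. For large $A$ these sums are finite, by Donnelly's upper bound in Weyl's law (\cite{Do}). Put $\delta=2/(n^2+1)$. Every cuspidal $\pi\in\Pi(G)$ has $2\sigma(\pi)\le1-\delta$ (\cite{LRS}). Together with Lemmas~\ref{lem:eisenstein} and~\ref{lem:residual}, this gives
\[
\mathcal S_G(YZ)\ll Z^{1-\delta}\mathcal C(Y)+(qYZ)^\e q\left(m+(YZ)^{n-1}\right).
\]
Insert this in Proposition~\ref{prop:growth}, apply Lemma~\ref{lem:cusp}, and sum over dyadic $V$. The power of $V$ in that lemma does not depend on $A$, so for large $A$ we obtain
\begin{equation}\label{eq:bootstrap}
\mathcal C_\varrho(Y)\ll(qYZ)^\e\left(q\left(m+(YZ)^{n-1}\right)+Z^{-\delta}\mathcal C(Y)\right)\dim\varrho.
\end{equation}
Let $\e<\delta/2$ and $Z=\lceil Z_0(qY)^{2\e/\delta}\rceil$, with $Z_0$ large in terms of $n$ and $\e$. For trivial $\varrho$, the coefficient of $\mathcal C(Y)$ on the right is then at most $1/2$. Therefore $\mathcal C(Y)\ll(qY)^{C\e}q(m+Y^{n-1})$. Substituting this in \eqref{eq:bootstrap} gives the bound for every $\varrho$. With Lemma~\ref{lem:residual}, Theorem~\ref{thm:adelic} is proved.\qed

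\section{Proof of Theorems~\ref{thm:lift}, \ref{thm:count} and \ref{thm:density}}\label{sec:final}

The passage from the spectrum to lifting follows \cite{Sa,KL,GK}. Transposition preserves $\|\cdot\|_\infty$, so we may work with the right action on $\Lambda\backslash\Gamma$. Let $q$ be three times the level of $\Lambda$, and let $H=\Lambda\bmod q$. Lemma~\ref{lem:level} gives $q\ll m^2$.

The components of $[G]/K_\infty\widetilde H$ are indexed by $(\Z/q\Z)^\times/\{\pm1\}$, and the identity component is $X_\Lambda$. The center acts on the indices by $n$-th powers. Hence $\gg q^{1-\e}$ components are isometric to $X_\Lambda$, compatibly with $\Omega_R$. Theorem~\ref{thm:adelic} with $Y=m^{1/(n-1)}$ now gives Theorem~\ref{thm:density}.

Fix a smooth bi-$\SO(n)$-invariant probability density $h$ of compact support on $\SL_n(\R)$, and a small neighborhood $\mathcal U$ of the identity. The sets $x\mathcal U$, for $x\in\Lambda\backslash\Gamma$, are disjoint in $\Lambda\backslash\SL_n(\R)$ and lie in $\Omega_2$. By Theorem~\ref{thm:adelic}, Lemma~\ref{lem:eisenstein} and \eqref{eq:localmass},
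\begin{equation}\label{eq:classical}
\int Y^{2\sigma(\nu_\varpi)}|\hat h(\nu_\varpi)|^2
\sum_{x\in\Lambda\backslash\Gamma}\int_{\mathcal U}|\varpi(xg)|^2dg\,d\varpi
\ll(mY)^\e(m+Y^{n-1}),
\end{equation}
where $\varpi$ now runs over the spectrum of $X_\Lambda$.

\begin{proof}[Proof of Theorem~\ref{thm:count}]
Let $k=1_{\{a_1\le CT\}}*h*h^*$. The number of pairs is
\[
\ll\sum_{x\in\Lambda\backslash\Gamma}\int_{\mathcal U}\sum_{\gamma\in\Lambda}k(g^{-1}x^{-1}\gamma xg)\,dg.
\]
If $a_1\le CT$, then $\prod a_i^{\Re\nu_{w(i)}}\le\prod(CT/a_i)^{\sigma(\nu)}\ll T^{n\sigma(\nu)}$, because $\sum\nu_i=0$. So \eqref{eq:spherical} gives $\hat k(\nu)\ll T^{(n^2-n)/2+n\sigma(\nu)+\e}|\hat h(\nu)|^2$. Expand the kernel spectrally and apply \eqref{eq:classical} with $Y=T^{n/2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lift}]
Put $X=m^{1/(n-1)}$ and $Y=cT^n$, with $c=c(n)>0$ small. We may assume $Y\ge X$. The measure $\mu=\mu_{1/Y}$, regarded on $\SL_n(\R)$, is supported on matrices of operator norm $Y^{1/n}$.

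The nonconstant spectrum satisfies $2\sigma\le n-3/2$. For Eisenstein series this holds because each inducing block has size less than $n$. For residual forms it follows from \eqref{eq:spehrange}. For cusp forms it follows from \cite{LRS} if $n\ge3$, and from Selberg's bound if $n=2$. By \eqref{eq:sphere}, on this part of the spectrum
\[
|\hat\mu(\nu)|^2\ll Y^{2\sigma(\nu)-(n-1)+\e}\le Y^\e(X/Y)^{1/2}X^{2\sigma(\nu)}/m.
\]
For $g\in\mathcal U$, let $b_x(z)=\sum_{\gamma\in\Lambda}h(g^{-1}x^{-1}\gamma z)$. Apply Parseval's identity, and \eqref{eq:classical} with $X$ in place of $Y$. For some $g\in\mathcal U$ we get
\[
\sum_{x\in\Lambda\backslash\Gamma}\left\|b_x*\mu-\frac1{\vol(\Lambda\backslash\SL_n(\R))}\right\|_2^2\ll(mY)^\e(X/Y)^{1/2}.
\]
Suppose that no $\gamma$ with $\|\gamma\|_\infty\le T$ satisfies $x\gamma=y$. If $c$ is small enough, $b_x*\mu$ vanishes on $y\mathcal U$. The volume is $\asymp m$, so this pair contributes $\gg m^{-2}$ to the left side. Hence the proportion of such pairs is $\ll(mT)^\e(X/T^n)^{1/2}$.
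\end{proof}

\begin{thebibliography}{99}
\bibitem{Ar1} J.~Arthur, The trace formula in invariant form, \emph{Ann. of Math.} 114 (1981), 1--74.
\bibitem{Ar2} J.~Arthur, On a family of distributions obtained from Eisenstein series I, \emph{Amer. J. Math.} 104 (1982), 1243--1288.
\bibitem{As} E.~Assing, A density theorem for Borel-type congruence subgroups and arithmetic applications, arXiv:2303.08925.
\bibitem{AB} E.~Assing and V.~Blomer, The density conjecture for principal congruence subgroups, \emph{Duke Math. J.} 173 (2024); arXiv:2204.08868.
\bibitem{ABN} E.~Assing, V.~Blomer and P.~D.~Nelson, Local analysis of the Kuznetsov formula and the density conjecture, arXiv:2404.05561.
\bibitem{Bl} V.~Blomer, Density theorems for $\GL(n)$, \emph{Invent. Math.} 232 (2023); arXiv:1906.07459.
\bibitem{Do} H.~Donnelly, On the cuspidal spectrum for finite volume symmetric spaces, \emph{J. Differential Geom.} 17 (1982), 239--253.
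\bibitem{DRS} W.~Duke, Z.~Rudnick and P.~Sarnak, Density of integer points on affine homogeneous varieties, \emph{Duke Math. J.} 71 (1993), 143--179.
\bibitem{FLM1} T.~Finis, E.~Lapid and W.~M\"uller, On the spectral side of Arthur's trace formula---absolute convergence, \emph{Ann. of Math.} 174 (2011), 173--195.
\bibitem{FLM2} T.~Finis, E.~Lapid and W.~M\"uller, Limit multiplicities for principal congruence subgroups of $\GL(n)$ and $\SL(n)$, \emph{J. Inst. Math. Jussieu} 14 (2015), 589--638.
\bibitem{GV} R.~Gangolli and V.~S.~Varadarajan, \emph{Harmonic Analysis of Spherical Functions on Real Reductive Groups}, Springer, 1988.
\bibitem{GK} K.~Golubev and A.~Kamber, On Sarnak's density conjecture and its applications, \emph{Forum Math. Sigma} 11 (2023); arXiv:2004.00373.
\bibitem{HC} Harish-Chandra, Discrete series for semisimple Lie groups II, \emph{Acta Math.} 116 (1966), 1--111.
\bibitem{Ho} R.~Howe, The Fourier transform and germs of characters (case of $\GL_n$ over a $p$-adic field), \emph{Math. Ann.} 208 (1974), 305--322.
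\bibitem{JPSS} H.~Jacquet, I.~Piatetski-Shapiro and J.~Shalika, Rankin--Selberg convolutions, \emph{Amer. J. Math.} 105 (1983), 367--464.
\bibitem{JZ} H.~Jacquet and D.~Zagier, Eisenstein series and the Selberg trace formula II, \emph{Trans. Amer. Math. Soc.} 300 (1987), 1--48.
\bibitem{JK} S.~Jana and A.~Kamber, On the local $L^2$-bound of the Eisenstein series, arXiv:2210.16291.
\bibitem{JL} D.~Jiang and B.~Liu, On Fourier coefficients of automorphic forms of $\GL(n)$, \emph{Int. Math. Res. Not.} (2013), 4029--4071.
\bibitem{KL} A.~Kamber and H.~Lavner, Optimal lifting for the projective action of $\SL_3(\Z)$, \emph{Algebra Number Theory} 17 (2023), no.~3; arXiv:1908.06682.
\bibitem{LS} A.~Lubotzky and D.~Segal, \emph{Subgroup Growth}, Birkh\"auser, 2003.
\bibitem{LRS} W.~Luo, Z.~Rudnick and P.~Sarnak, On Selberg's eigenvalue conjecture, \emph{Geom. Funct. Anal.} 5 (1995), 387--401.
\bibitem{MW} C.~M\oe glin and J.-L.~Waldspurger, Le spectre r\'esiduel de $\GL(n)$, \emph{Ann. Sci. \'Ecole Norm. Sup.} 22 (1989), 605--674.
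\bibitem{OS} O.~Offen and E.~Sayag, Global mixed periods and local Klyachko models for the general linear group, arXiv:0710.3492.
\bibitem{Sa} P.~Sarnak, Letter to Stephen D.~Miller and Naser Talebizadeh Sardari on optimal strong approximation, 2015.
\bibitem{SX} P.~Sarnak and X.~Xue, Bounds for multiplicities of automorphic representations, \emph{Duke Math. J.} 64 (1991), 207--227.
\bibitem{Se} D.~Segal, Ideals of finite index in a polynomial ring, \emph{Quart. J. Math.} 48 (1997), 83--92.
\bibitem{St} E.~M.~Stein, Analysis in matrix spaces and some new representations of $\SL(N,\C)$, \emph{Ann. of Math.} 86 (1967), 461--490.
\end{thebibliography}
\end{document}
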